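\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Scatterers determined by their resonances]{Scatterers determined by their resonances on a generic cone, a Fredholm determinant and applications to obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse resonance problem for Schr\"odinger operators on manifolds of dimension $n\ge2$ with a fixed generic conic end, carrying an inverse-square potential. The set of resonances determines the topology, the boundary, the metric and the potential of the compact part, on which no symmetry, analyticity, non-trapping or genericity is imposed. The proof identifies the sheets of the logarithmic cover with a dense orbit in an infinite torus, where the resonances become the zeros of a Fredholm determinant that is affine in each variable.

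As an application, we find an arbitrarily small potential $W=O(|x|^{-2})$ on $\R^n$ such that the resonances of $-\Delta+q+W$ outside an obstacle determine both the obstacle and $q$, for all smooth obstacles and real potentials in a given ball. We do not settle the case $W=0$.
\end{abstract}

\maketitle

\section{Introduction}

The inverse resonance problem is the counterpart, for open systems, of Kac's question \cite{K66} on hearing the shape of a drum. It asks whether a compact scatterer, placed in a known background, is determined by its resonances; see \cite{DZ19,Z17} for the general theory. For potentials on the half-line the answer is affirmative \cite{Ko04}. In higher dimensions, uniqueness has been proved for special scatterers: the ball in $\R^3$ by Hassell and Zworski \cite{HZ99}, certain symmetric analytic obstacles in the plane by Zelditch \cite{Ze04}, and radial potentials in the semiclassical regime by Datchev and Hezari \cite{DH12}. For larger classes there are finiteness and compactness theorems \cite{BJP05,BP11,HW18}.

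As for counterexamples, there are non-isometric manifolds with the same resonances whose ends are hyperbolic \cite{GZ97} or Euclidean \cite{BP01,GPS05}. These ends are very symmetric, and this leaves the following question.
\medskip

\noindent{\bf Q:} {\it In dimension $n\ge2$, is there an end such that every scatterer with that end is determined by its resonances?}
\medskip

We show that a generic conic end has this property. Let $(Y,h)$ be a closed connected Riemannian manifold of dimension $n-1\ge1$, and fix a non-zero $\chi\in C_0^\infty((\frac74,2))$ with $\chi\ge0$. Given real $a,b\in C^\infty(Y)$, we equip the {\it end} $\mathcal E=[1,\infty)\times Y$ with the metric and potential
\begin{equation}\label{end}
g_0=dr^2+r^2h,\qquad V_0=\frac{a(y)}{r^2}+\chi(r)b(y).
\end{equation}
We assume that $L=-\Delta_h+a+\frac{(n-2)^2}4$ is positive. Its eigenvalues are denoted by $\nu_j^2$, where $0<\nu_1\le\nu_2\le\dots$, and $\{\phi_j\}$ is a real orthonormal basis of corresponding eigenfunctions.

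\begin{definition}\label{admissible} The end is {\it admissible} if
\begin{itemize}
\item[(A1)] the numbers $1,\nu_1,\nu_2,\dots$ are linearly independent over $\mathbb Q$;
\item[(A2)] $|\sin\pi\nu_j|\ge e^{-\nu_j}$ for all large $j$;
\item[(A3)] $b_j:=\int_Yb\,\phi_1\phi_j\ne0$ for all $j\ge2$.
\end{itemize}
\end{definition}

These conditions are generic for every $(Y,h)$, and they can be met with $a$ and $b$ arbitrarily small (Lemma \ref{generic}).

A {\it scatterer} is a smooth connected Riemannian manifold $M=K\cup\mathcal E$, with $K$ compact, together with a smooth real potential $V$, such that the metric $g$ and $V$ are given by (\ref{end}) on $\mathcal E$. We allow $M$ to have a boundary, disjoint from $\mathcal E$, on which the Dirichlet condition is always imposed. Put $P=-\Delta_g+V$. A point $k$ of the logarithmic cover of $\C\setminus\{0\}$ is a {\it resonance} if the equation $(P-k^2)u=0$ has a non-zero smooth solution which is outgoing, that is,
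\begin{equation}\label{outgoing}
u(r,y)=r^{1-\frac n2}\sum_jc_jH^{(1)}_{\nu_j}(kr)\phi_j(y),\qquad r\ge2,
\end{equation}
where $H^{(1)}_\nu$ is the Hankel function. We do not record multiplicities. (For the distribution of resonances on a truncated cone, see \cite{BY20}.)

We can now answer the question.

\begin{theorem}\label{main} Let $(M_1,g_1,V_1)$ and $(M_2,g_2,V_2)$ be scatterers with the same admissible end. Suppose that, for some $\vartheta\in\R$, they have the same resonances in the region $\arg k>\vartheta$.
\medskip

(i) Their Dirichlet-to-Neumann maps on $\{r=2\}$ coincide at all energies.
\medskip

(ii) There is an isometry $\Psi:M_1\to M_2$, equal to the identity on $\mathcal E$, with $V_1=V_2\circ\Psi$.
\end{theorem}

In Sec. \ref{reduction} we deduce (ii) from (i) and encode the Dirichlet-to-Neumann map in a symmetric matrix. In Sec. \ref{minors} we show that the resonances determine the principal minors of this matrix, and hence the matrix itself up to signs. The signs are fixed by an estimate proved in Sec. \ref{estimate}, which is the only purpose of the term $\chi b$. Sec. \ref{sharpness} shows that (A3) cannot be omitted.

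Theorem \ref{main} can be compared with the theorem of Gutkin and Smilansky \cite{GS01} that the spectrum determines a simple metric graph with rationally independent edge lengths. There the arithmetic condition restricts the unknown object, while here it restricts only the background. Treating incommensurable exponentials as independent variables is an idea of H.~Bohr, used for graphs by Barra and Gaspard \cite{BG00}. For the relation between the sheets of the logarithmic cover in even-dimensional Euclidean scattering, see Christiansen and Hislop \cite{CH10}.

\subsection{A Euclidean perspective} When $Y$ is the round sphere, $\mathcal E$ is the exterior of the unit ball in $\R^n$. Theorem \ref{main} then says that one fixed, arbitrarily weak, external potential makes every obstacle, potential and metric audible; see Sec. \ref{application}. We stress that the external potential cannot be taken to be zero in our argument. Without it the statement for metrics is false, and we make no claim about obstacles or potentials.

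\subsection{Notation:} We write $X\lesssim X'$ or $X=O(X')$ if $|X|\le CX'$ for a constant $C$. Functions on $Y$ are identified with their sequences of coefficients in the basis $\{\phi_j\}$. The norm of $L^2=L^2(Y)$ is $\|\cdot\|$, the {\it bilinear} pairing is $(\cdot,\cdot)$, and ``symmetric'' refers to this pairing. We put $N=\sqrt L=\diag(\nu_j)$, with domain $H^1=H^1(Y)$. Primes on functions denote $r$-derivatives. We parametrize the logarithmic cover by
$$k=ie^{\zeta/2},\qquad s=-k^2=e^\zeta,\qquad \zeta\in\C,$$
and call $\zeta$ a resonance if $k$ is one.

\section{Reduction of the proof to the recovery of a symmetric matrix}\label{reduction}

Let $M(\rho)=K\cup([1,\rho]\times Y)$. On the end, the substitution $w=r^{(n-1)/2}u$ turns $(P+s)u=0$ into
\begin{equation}\label{ode}
w''=\Big(\frac{L-\frac14}{r^2}+\chi(r)b+s\Big)w.
\end{equation}
If $-s$ is not a Dirichlet eigenvalue of $P$ on $M(2)$, the Dirichlet-to-Neumann map $\Lambda(s):H^1\to L^2$ sends $w(2)$ to $w'(2)$, where $(P+s)u=0$ in $M(2)$. It is symmetric by Green's formula. It is also a pseudodifferential operator with principal symbol $\frac12|\xi|_h$ (see \cite{LU89}), so that
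\begin{equation}\label{dn}
\Lambda(s)=\tfrac12N+E_0(s),
\end{equation}
with $E_0(s)$ bounded on $L^2$. The family $E_0$ is meromorphic in $s$. Its poles are the points $-\lambda$, where $\lambda$ is a Dirichlet eigenvalue. They are simple, and the residue is a fixed non-zero multiple of $\sum_\psi\partial_r\psi\otimes\partial_r\psi$, where $\psi$ runs through a real orthonormal basis of the eigenspace and the derivatives are taken at $r=2$.

We shall use the following consequence of the boundary control method.

\begin{theorem}[\cite{BK92}; {\cite[\S4.4]{KKL01}}]\label{bc} Consider two smooth compact connected Riemannian manifolds with smooth real potentials, whose boundaries share a non-empty open set $\Gamma$. Suppose that the Dirichlet eigenvalues of the two Schr\"odinger operators agree, and that orthonormal bases of eigenfunctions can be chosen whose normal derivatives agree on $\Gamma$. Then there is an isometry between the manifolds which fixes $\Gamma$ pointwise and carries one potential to the other.
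\end{theorem}

By unique continuation, the functions $\partial_r\psi$ in a residue are linearly independent. The residue therefore determines them up to an orthogonal change of basis. Hence (i) and Theorem \ref{bc} give an isometry $M_1(2)\to M_2(2)$ which fixes $\{r=2\}$ and preserves the potential. It preserves normal geodesics, so it is the identity for $1\le r\le2$, and it extends by the identity. Thus (i) implies (ii).

We next rewrite $\Lambda$ in a basis adapted to the cone. Since $\nu_j\notin\mathbb Z$, the $j$-th component of (\ref{ode}) has, for $r\ge2$, the solutions
$$f_j^\pm(r,s)=\Big(\frac r2\Big)^{\frac12\pm\nu_j}\sum_{m\ge0}\frac{(sr^2/4)^m}{m!\,(1\pm\nu_j)(2\pm\nu_j)\cdots(m\pm\nu_j)}.$$
They are entire in $s$, and $f_j^-(f_j^+)'-(f_j^-)'f_j^+=\nu_j$. The function $H^{(1)}_\nu(ix)$ is a constant multiple of $I_{-\nu}(x)-I_\nu(x)$, so (\ref{outgoing}) says that the $j$-th component of $w$ is a multiple of
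\begin{equation}\label{hankel}
f_j^--\gamma_je^{\nu_j\zeta}f_j^+,\qquad \gamma_j=\frac{\Gamma(1-\nu_j)}{\Gamma(1+\nu_j)}=\frac{\pi}{\sin(\pi\nu_j)\Gamma(\nu_j)\Gamma(1+\nu_j)}.
\end{equation}
By (A2), Stirling's formula and Weyl's law,
\begin{equation}\label{gamma}
\sum_j|\gamma_j|R^{\nu_j}<\infty\quad\text{for every }R>0.
\end{equation}

For large $j$ and all $m\ge1$, the product $|(1\pm\nu_j)\cdots(m\pm\nu_j)|$ is at least $\nu_j-1$. This is clear unless the sign is negative and $m\ge\lfloor\nu_j\rfloor$. In that case the product is at least $\frac12(\lfloor\nu_j\rfloor-1)!\operatorname{dist}(\nu_j,\mathbb Z)$, and (A2) applies. It follows that, locally uniformly in $r$ and $s$,
\begin{equation}\label{asymptotics}
f_j^\pm=\Big(\frac r2\Big)^{\frac12\pm\nu_j}\big(1+O(\nu_j^{-1})\big),\qquad
(f_j^\pm)'=\Big(\frac r2\Big)^{\frac12\pm\nu_j}\Big(\pm\frac{\nu_j}r+O(1)\Big).
\end{equation}

Fix $s_0>1+\sup|V_1|+\sup|V_2|$, and put
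$$f_j=f_j^+,\qquad d_j=f_j^--\gamma_js_0^{\nu_j}f_j^+.$$
Let $f,f',d,d'$ be the diagonal operators formed from the values of $f_j,f_j',d_j,d_j'$ at $r=2$. They satisfy $df'-d'f=N$, and by (\ref{gamma}) and (\ref{asymptotics}) the operators
\begin{equation}\label{bounded}
N(f-I),\qquad N(d-I),\qquad f'-\tfrac12N,\qquad d'+\tfrac12N
\end{equation}
are bounded and entire in $s$. Consequently, every element of $H^1\times L^2$ can be written uniquely as
\begin{equation}\label{cauchy}
(f\alpha+d\beta,\ f'\alpha+d'\beta),\qquad \alpha,\beta\in H^1.
\end{equation}

\begin{lemma}\label{matrix} For each of the two scatterers there are a closed discrete set $\Sigma\subset\C\setminus\{s_0\}$, containing the poles of $\Lambda$, and a meromorphic family $T(s)$ of bounded symmetric operators on $L^2$, holomorphic off $\Sigma$, with the following property. For $s\notin\Sigma$, the pair (\ref{cauchy}) lies on the graph of $\Lambda(s)$ if and only if $N\beta=T(s)\alpha$.
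\end{lemma}

To prove the lemma, note that the pair lies on the graph precisely when
$$(N+E_1)\beta=E_2\alpha,\qquad\text{where}\quad E_1=\Lambda d-d'-N,\quad E_2=f'-\Lambda f.$$
By (\ref{dn}) and (\ref{bounded}), $E_1$ and $E_2$ are meromorphic families of bounded operators with poles of finite rank, and $E_1N^{-1}$ is compact.

We claim that $N+E_1(s_0)$ is injective. By (\ref{hankel}), $d_j(\cdot,s_0)$ is a non-zero real solution, decaying at infinity, of an equation $v''=c(r)v$ with $c>0$. Hence $d_jd_j'<0$. On the other hand, $\Lambda(s_0)\ge0$ by Green's formula. If $(N+E_1(s_0))\beta=0$, then
$$0\le(\Lambda d\beta,\overline{d\beta})=\sum_jd_jd_j'|\beta_j|^2,$$
and so $\beta=0$.

By the meromorphic Fredholm theorem \cite[Appendix C]{DZ19}, we may now take $T=(I+E_1N^{-1})^{-1}E_2$. For two pairs on the graph, the symmetry of $\Lambda$ and the identity $df'-d'f=N$ give $(\alpha,N\tilde\beta)=(N\beta,\tilde\alpha)$. Thus $T$ is symmetric, and the lemma is proved.

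From now on $\Sigma$ denotes the union of the two exceptional sets. It remains to show that $T_1=T_2$.

\section{Reducing the recovery of the matrix to a sign estimate}\label{minors}

Let $\mathcal D_R$ be the set of complex sequences $\tau$ with $|\tau_j|\le R^{\nu_j}$ for all $j$, with the product topology, and let $\mathcal D=\bigcup_R\mathcal D_R$. For $\tau\in\mathcal D$, $s\notin\Sigma$ and $\ell=1,2$, define
\begin{equation}\label{det}
F_\ell(s,\tau)=\det\big(I+Z(\tau)T_\ell(s)\big),\qquad Z(\tau)=\diag\Big(\frac{\gamma_j}{\nu_j}\big(\tau_j-s_0^{\nu_j}\big)\Big).
\end{equation}
By (\ref{gamma}), $Z$ is continuous from $\mathcal D_R$ to the trace class. Thus $F_\ell$ is continuous on $(\C\setminus\Sigma)\times\mathcal D_R$ and holomorphic in $s$. It is affine in each $\tau_j$, since a change of $\tau_j$ is a perturbation of rank one.

Let $\Omega=\{\zeta:e^\zeta\notin\Sigma\}$. This is the complement of a closed discrete set, so it is connected.

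\begin{lemma}\label{zeros} A point $\zeta\in\Omega$ is a resonance of the $\ell$-th scatterer if and only if $F_\ell\big(e^\zeta,(e^{\nu_j\zeta})_j\big)=0$.
\end{lemma}

Indeed, put $Z=Z((e^{\nu_j\zeta})_j)$. By (\ref{hankel}), a solution with Cauchy data (\ref{cauchy}) at $r=2$ is outgoing exactly when $\alpha=-ZN\beta$. An outgoing solution therefore satisfies $(I+ZT_\ell)\alpha=0$. If $\alpha=0$, then $\beta=0$, and the solution vanishes by unique continuation. Conversely, let $\alpha\ne0$ lie in the kernel of $I+ZT_\ell$, and put $\beta=N^{-1}T_\ell\alpha\in H^1$. By (\ref{gamma}), $\alpha_j=O(R^{-\nu_j})$ for every $R$. Hence $\sum_j(\alpha_jf_j+\beta_jd_j)\phi_j$ converges in $C([2,\rho];H^1)\cap C^1([2,\rho];L^2)$ for every $\rho>2$. By Lemma \ref{matrix}, its Cauchy data match those of a solution in $M_\ell(2)$. Together they form a non-zero outgoing weak solution, which is smooth by ellipticity. This proves the lemma.

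The estimate that we need is the following; its proof is given in \S\ref{estimate}.

\begin{theorem}\label{coupling} For every scatterer and every $j\ge2$ with $b_j\ne0$, the number $(\Lambda(s)\phi_1,\phi_j)$ is non-zero and has the sign of $b_j$ for all sufficiently large real $s$.
\end{theorem}

Granting this, we turn to the main step.

\begin{lemma}\label{equalminors} For $s\notin\Sigma$, the matrices $T_1(s)$ and $T_2(s)$ have the same finite principal minors.
\end{lemma}

We shall use the following principle twice. Suppose that a function on $\mathcal D$ is continuous on each $\mathcal D_R$, and is a polynomial in every finite set of coordinates. {\it If it vanishes on a torus $\{\tau:|\tau_j|=\rho^{\nu_j}\ \forall j\}$, $\rho>0$, then it vanishes identically.} Indeed, it vanishes at every sequence that differs from a point of the torus in finitely many coordinates, and these sequences are dense in $\mathcal D_R$ for $R\ge\rho$.

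Let $\T^\infty$ be the product of countably many unit circles. For $\zeta\in\Omega$ and $t\in\T^\infty$, set
$$G_\ell(\zeta,t)=F_\ell\big(e^\zeta,(t_je^{\nu_j\zeta})_j\big).$$
With $\omega=(e^{2\pi i\nu_j})_j$ and coordinatewise multiplication, we have
\begin{equation}\label{monodromy}
G_\ell(\zeta+2\pi im,t)=G_\ell(\zeta,\omega^mt),\qquad m\in\mathbb Z.
\end{equation}
By (A1) and Kronecker's theorem, every point of $\T^\infty$ is a limit of $\omega^m$ along some sequence $m\to+\infty$.
\medskip

{\it Step 1. For every $t\in\T^\infty$, the functions $G_1(\cdot,t)$ and $G_2(\cdot,t)$ have the same zeros.} Neither vanishes identically. Otherwise (\ref{monodromy}) and density would give $G_\ell\equiv0$ on $\Omega\times\T^\infty$, whereas $G_\ell(\log s_0,1)=1$.

Suppose that $G_1(\zeta_0,t)=0$, and let $\omega^m\to t$ with $m\to+\infty$. By Hurwitz's theorem there are points $\zeta_m\to\zeta_0$ with $G_1(\zeta_m,\omega^m)=0$. By (\ref{monodromy}) and Lemma \ref{zeros}, $\zeta_m+2\pi im$ is a resonance of the first scatterer. For large $m$ it is then a resonance of the second, so $G_2(\zeta_m,\omega^m)=0$. In the limit $G_2(\zeta_0,t)=0$. The roles of the scatterers can be exchanged.
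\medskip

Now fix $j$, let $\hat t$ denote the coordinates of $t$ other than $t_j$, and write
$$G_\ell(\zeta,t)=A_\ell(\zeta,\hat t)+t_jB_\ell(\zeta,\hat t).$$
Then (\ref{monodromy}) becomes
\begin{equation}\label{AB}
A_\ell(\zeta+2\pi im,\hat t)=A_\ell(\zeta,\hat\omega^m\hat t),\qquad
B_\ell(\zeta+2\pi im,\hat t)=\omega_j^mB_\ell(\zeta,\hat\omega^m\hat t).
\end{equation}

{\it Step 2. For no $\hat t$ does $B_\ell(\cdot,\hat t)$ vanish identically.} If it did for one $\hat t$, then by (\ref{AB}) it would for all. By the principle above, $F_\ell(s,\cdot)$ would be independent of $\tau_j$ for all $s\notin\Sigma\cup\{0\}$. Observe that if $Z$ has only finitely many non-zero entries $z_p$, then
\begin{equation}\label{expansion}
\det(I+ZT)=\sum_S\det\big(T^{pq}\big)_{p,q\in S}\prod_{p\in S}z_p,
\end{equation}
where $S$ runs over finite sets of indices and $T^{pq}=(T\phi_q,\phi_p)$. Taking $S=\{j\}$ and $S=\{j,p\}$ and using symmetry, we would get $T_\ell\phi_j=0$. By Lemma \ref{matrix}, $\Lambda_\ell f\phi_j=f'\phi_j$. Since $f_j(2,s)>0$ for $s>0$, the function $\phi_j$ would be an eigenvector of $\Lambda_\ell(s)$ for all positive $s\notin\Sigma$. As $\Lambda_\ell$ is symmetric, this contradicts (A3) and Theorem \ref{coupling}, both for $j=1$ and for $j\ge2$.
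\medskip

{\it Step 3. We have $A_1B_2=A_2B_1$.} Fix $\hat t$. By Step 2, the quotients $Q_\ell=-A_\ell/B_\ell$ are meromorphic on $\Omega$.

Suppose first that $|Q_1|=1$ somewhere. Then the set $\{|Q_1|=1\}$ is uncountable, because $Q_1$ is either constant or an open map. At each point $\zeta$ of this set, $G_1$ vanishes for the choice $t_j=Q_1(\zeta)$. By Step 1 so does $G_2$. Thus the holomorphic function $A_1B_2-A_2B_1$ has uncountably many zeros, and vanishes identically. The same argument applies if $|Q_2|=1$ somewhere.

In the remaining case, each $Q_\ell$ maps the connected set $\Omega$ into one component of the complement of the unit circle in the Riemann sphere. The points of $\C\setminus\Omega$ are then removable singularities of $Q_\ell$ or of $1/Q_\ell$, and Liouville's theorem shows that $Q_\ell$ is a constant $c_\ell\in\C$. Evaluate the identity $A_\ell=-c_\ell B_\ell$ at $\zeta+2\pi im$, along a sequence for which $\hat\omega^m\to1$ and $\omega_j^m\to-1$. By (\ref{AB}) we obtain $A_\ell=c_\ell B_\ell$. Hence $A_1=A_2=0$, which completes Step 3.
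\medskip

Step 3 says that $F_1\partial_{\tau_j}F_2-F_2\partial_{\tau_j}F_1$ vanishes on the torus $|\tau_p|=|s|^{\nu_p}$, for every $j$ and every $s\notin\Sigma\cup\{0\}$. By the principle above it vanishes on $\mathcal D$. Given $J$, set $\tau_p=s_0^{\nu_p}$ for $p>J$. Then $F_1$ and $F_2$ become polynomials in $z_1,\dots,z_J$ which equal $1$ at the origin and whose quotient has zero gradient. They therefore coincide, and (\ref{expansion}) proves Lemma \ref{equalminors}, the case $s=0$ following by continuity.

\medskip

It is classical that principal minors determine a symmetric matrix up to conjugation by signs \cite{ES80}. We recall the argument, working over the field of meromorphic functions of $s$. The minors of orders one and two show that $T_1$ and $T_2$ have the same diagonal, and that $T_2^{pq}=\sigma_{pq}T_1^{pq}$ with constants $\sigma_{pq}=\pm1$. Join $p\ne q$ by an edge if $T_1^{pq}\not\equiv0$. The minor on the vertices of a chordless cycle is $\pm2$ times the product of the entries along the cycle, plus a polynomial in the diagonal entries and the squares of the other entries. So the product of the $\sigma_{pq}$ along a chordless cycle is $1$. Splitting along chords extends this to all cycles. Consequently there are signs $\epsilon_p$ with $\sigma_{pq}=\epsilon_p\epsilon_q$ on every edge, and
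$$T_2(s)=DT_1(s)D,\qquad D=\diag(\epsilon_p).$$

The operator $D$ commutes with $N,f,f',d,d'$. By Lemma \ref{matrix}, $\Lambda_2(s)=D\Lambda_1(s)D$, and in particular
$$(\Lambda_2(s)\phi_1,\phi_j)=\epsilon_1\epsilon_j(\Lambda_1(s)\phi_1,\phi_j).$$
By (A3) and Theorem \ref{coupling}, for $j\ge2$ and large $s$ both pairings are non-zero and have the same sign. Hence $D=\pm I$ and $\Lambda_1=\Lambda_2$. Theorem \ref{main} is thereby reduced to Theorem \ref{coupling}.

\section{Estimating the coupling between the modes}\label{estimate}

Put $C_0=\frac14+\sup|\chi b|$ and $s=\kappa^2+C_0$, with $\kappa$ large. Write $x=2-r$, so that $0\le x\le\frac14$ on the support of $\chi$. In this section all functions are real, and constants may depend on $j$ but not on $\kappa$.

We begin with a comparison principle. Let $U$ be smooth on $[1,2]\times Y$ and satisfy $U''=(\mathcal A(r)+s)U+H$, where $\mathcal A(r)\ge-C_0$. Wherever $U(r)\ne0$, Cauchy--Schwarz gives
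$$\|U\|''\ge\frac{(U'',U)}{\|U\|}\ge\kappa^2\|U\|-\|H\|.$$
Let $\mu\ge0$ satisfy $\mu''\le\kappa^2\mu-\|H\|$. Then $\|U\|-\mu$ has no positive interior maximum. So if $\|U\|\le\mu$ at $r=1$ and $r=2$, the same holds on $[1,2]$.

Let $(P+s)u=0$ in $M(2)$, with $w(2)=\phi_1$. By Green's formula,
$$\frac{d}{dr}\|u(r)\|^2=2r^{1-n}\int_{M(r)}\big(|\nabla u|^2+(V+s)u^2\big)\ge0,$$
and so $\|w(1)\|\le1$. This is all that we need to know about the interior of the scatterer. The comparison principle, applied to (\ref{ode}), gives $\|w(r)\|\le e^{-\kappa x}+e^{-\kappa(1-x)}$. It follows that
\begin{equation}\label{source}
\|\chi(r)b\,w(r)\|\le2C_0e^{-\kappa x},\qquad 1\le r\le2.
\end{equation}

For $p\in\{1,j\}$, let $v_p$ be the scalar solution of
$$v_p''=\Big(\frac{\nu_p^2-\frac14}{r^2}+s\Big)v_p,\qquad v_p(1)=0,\quad v_p(2)=1.$$
The coefficient lies between $\kappa^2$ and $\tilde\kappa^2$, where $\tilde\kappa=\kappa+O(\kappa^{-1})$. By the maximum principle,
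$$\frac{\sinh\tilde\kappa(1-x)}{\sinh\tilde\kappa}\le v_p\le\frac{\sinh\kappa(1-x)}{\sinh\kappa}.$$
Therefore
\begin{equation}\label{scalar}
v_p=e^{-\kappa x}\big(1+O(\kappa^{-1})\big)\quad\text{for }x\le\tfrac14,\qquad |v_p'(1)|\lesssim\kappa e^{-\kappa}.
\end{equation}

Next, apply the comparison principle to $U=w-v_1\phi_1$, with $\mathcal A=r^{-2}(L-\frac14)$ and $H=\chi bw$. Since $U(2)=0$ and $\|U(1)\|\le1$, the bound (\ref{source}) allows us to take $\mu=C_0\kappa^{-1}xe^{-\kappa x}+e^{-\kappa(1-x)}$. Together with (\ref{scalar}), this yields
\begin{equation}\label{profile}
\|w(r)-e^{-\kappa x}\phi_1\|\lesssim\kappa^{-1}e^{-\kappa x}\quad\text{for }x\le\tfrac14.
\end{equation}

Finally, the component $w_j=(w,\phi_j)$ satisfies $w_j(2)=0$, $|w_j(1)|\le1$ and
$$(w_j'v_j-w_jv_j')'=\chi\,(bw,\phi_j)\,v_j.$$
Integrating over $[1,2]$ and using (\ref{scalar}) and (\ref{profile}), we obtain
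$$(\Lambda(s)\phi_1,\phi_j)=w_j'(2)=\big(b_j+O(\kappa^{-1})\big)\int_1^2\chi(r)e^{-2\kappa(2-r)}\,dr+O(\kappa e^{-\kappa}).$$
The integral is at least $e^{-\kappa/2}\int\chi$, so the last term is negligible. This establishes Theorem \ref{coupling}, and with it Theorem \ref{main}.

\section{Sharpness of the hypotheses}\label{sharpness}

Some restriction on the end is unavoidable, in view of the isoresonant manifolds with Euclidean ends in \cite{BP01,GPS05}. For these $a=b=0$, and the numbers $2\nu_j$ are integers.

The arithmetic conditions do not suffice on their own. Let $Y$ be the unit circle, $a=c+\cos\theta$ with $c>1$, and $b=0$. In the basis $\{e^{im\theta}\}$, the operator $L$ is a Jacobi matrix with non-zero off-diagonal entries. The Wronskian of two square-summable solutions of the eigenvalue equation is constant and tends to zero, so the spectrum is simple. By Lemma \ref{generic} below, (A1) and (A2) hold for almost every $c>1$.

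Now let $V$ be a smooth real potential on $\R^2$ which equals $a(\theta)r^{-2}$ for $r\ge1$ and is not even in $x_2$. Then $V(x_1,x_2)$ and $V(x_1,-x_2)$ have the same end and the same resonances. However, an isometry of $\R^2$ which fixes the end is the identity. Thus both parts of Theorem \ref{main} fail without (A3). We do not know whether (A2) is necessary.

\section{Application to obstacles and potentials}\label{application}

We first check that admissible ends are plentiful. By a theorem of Albert \cite{A75}, the spectrum of $-\Delta_h+a$ is simple for a residual set of real $a\in C^\infty(Y)$.

\begin{lemma}\label{generic} Suppose that $-\Delta_h+a$ has simple spectrum. Then $a+c$ satisfies (A1) and (A2) for almost every constant $c$ such that $L+c>0$, and (A3) holds for a residual set of real $b\in C^\infty(Y)$. In particular, there are admissible ends with $a$ and $b$ arbitrarily small in $C^\infty(Y)$.
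\end{lemma}

To see this, let $\lambda_1<\lambda_2<\dots$ be the eigenvalues of $L$, so that the exponents for $a+c$ are $\nu_j(c)=\sqrt{\lambda_j+c}$. Consider a finite sum $m_0+\sum_jm_j\nu_j(c)$ with integer coefficients, and let $j\ge1$ be the least index with $m_j\ne0$. The sum is analytic for $c>-\lambda_j$, and its derivative is unbounded as $c\searrow-\lambda_j$. It therefore has only countably many zeros, and (A1) fails for only countably many $c$.

As $c$ runs over a compact interval, $\nu_j(c)$ runs over an interval of bounded length with derivative $1/(2\nu_j)$. For large $j$, the set of these $c$ with $|\sin\pi\nu_j|<e^{-\nu_j}$ thus has measure $\lesssim\sqrt{\lambda_j}\,e^{-\sqrt{\lambda_j}}$. This is summable by Weyl's law, and the Borel--Cantelli lemma gives (A2).

The eigenfunctions do not depend on $c$, and $\phi_1$ has no zeros. So each condition in (A3) removes a closed hyperplane of functions $b$. For the last assertion, start from a small $a$ with simple spectrum, and take a small $c>\sup|a|$ and a small $b$.

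\begin{corollary}\label{euclid} Let $n\ge2$, $\varepsilon>0$ and $m\in\mathbb N$, and put $\mathcal B=\{x\in\R^n:|x|<\frac12\}$. There is a real $W\in C^\infty(\R^n)$, vanishing on $\mathcal B$ and satisfying
$$|\nabla^pW(x)|\le\varepsilon|x|^{-2-p},\qquad 0\le p\le m,$$
with the following properties.
\medskip

(i) Let $\mathcal O\subset\mathcal B$ range over smooth compact obstacles with connected complement, possibly empty, and $q$ over real functions in $C_0^\infty(\mathcal B)$. The resonances of $-\Delta+q+W$ on $\R^n\setminus\mathcal O$, with the Dirichlet condition, determine $\mathcal O$ and the restriction of $q$ to its complement.
\medskip

(ii) Let $g$ range over smooth metrics on $\R^n$ which are Euclidean outside $\mathcal B$. The resonances of $-\Delta_g+W$ determine $g$ up to a diffeomorphism equal to the identity for $|x|\ge1$.
\end{corollary}

Take $Y=S^{n-1}$, choose a sufficiently small admissible pair $a,b$ by Lemma \ref{generic}, and put
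$$W(ry)=\eta(r)\frac{a(y)}{r^2}+\chi(r)b(y),$$
where $\eta$ is smooth, vanishes for $r\le\frac12$ and equals $1$ for $r\ge1$. All the operators in the corollary then define scatterers with the same admissible end, and (ii) is a case of Theorem \ref{main}. For (i), it remains to note that an isometry between connected Euclidean domains which fixes an open set pointwise is the identity.

\end{document}
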